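# On the Entropy Region of Four Random Variables: No Finite Algebraic Description and No Cardinality Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Outer bounds for networks with correlated sources are optimizations over the closed cone of entropy functions of sources, link messages and auxiliary random variables. For three variables this cone is polyhedral. For four variables it is not, and it has been open whether finitely many polynomial inequalities describe it. This paper shows that they do not. We study two correlated sources and two auxiliary variables that are within $\delta$ of being common information. Their largest violation of the Ingleton inequality lies between constant multiples of $\delta\sqrt{\log(1/\delta)}$ and $\delta\log(1/\delta)$, which is impossible for a semialgebraic cone. We also show that the four-variable cone is not generated by random variables of any bounded alphabet size. Both results come from one explicit construction based on Behrend's spheres.

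## I. Introduction

Converse bounds for network coding are usually stated in terms of entropy functions. The topology imposes linear constraints on the joint entropies of the sources and link messages, and these entropies must lie in the closed cone $\overline{\Gamma^*}$ of entropy functions. Thakor, Chan and Grant [1], [2] brought source correlation into this framework by adjoining auxiliary random variables, such as approximate common information. Whether their bounds can be evaluated exactly depends on whether $\overline{\Gamma^*}$ can be written down. By a duality theorem of Chan and Grant [3], this difficulty cannot be avoided by a different formulation.

For three variables the cone is given by the Shannon inequalities [4]. For four variables further inequalities are needed [5], in fact infinitely many [6]. This does not rule out a finite description. The cone of positive semidefinite matrices also needs infinitely many linear inequalities, yet finitely many polynomial inequalities define it. Likewise, many regions in multiterminal information theory are curved, yet are generated by random variables on alphabets of bounded size.

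This leaves a basic question: *does the entropy region of four random variables have a finite description of either kind?* We show that it has neither.

1. The cone $\overline{\Gamma_N^*}$ is semialgebraic if and only if $N\le3$ (Theorem 2). This settles a question of Gómez, Mejía and Montoya [8].
2. For every $m$, some linear inequality holds for all quadruples of $m$-ary random variables but fails in general (Theorem 3).

### Organization

Section II reviews the outer bounds, the facts we need about semialgebraic sets, and earlier work. Section III estimates how far two almost common auxiliary variables can violate the Ingleton inequality. Section IV deduces the two main theorems and a consequence for networks. Section V relates the remaining gap in our estimate to the Ruzsa–Szemerédi problem.

## II. Background

All random variables take finitely many values, and $\log$ is to base 2.

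### A. Geometric Bounds

The entropy function of $N$ random variables is the vector of their $2^N-1$ joint entropies. The set of all such vectors is $\Gamma_N^*$. Its closure $\overline{\Gamma_N^*}$ is a convex cone contained in the polyhedral cone $\Gamma_N$ of polymatroids, with equality for $N\le3$ [4]. We regard linear combinations of joint entropies as linear functionals on these cones.

Consider an acyclic network of error-free links with fixed memoryless sources. Let $\mathcal R_{\rm cs}$ be the set of link capacity tuples at which all demands can be met with vanishing error probability. Choose finitely many auxiliary random variables and a set $\Lambda\supseteq\overline{\Gamma^*}$. Following [1], let $\mathcal R'_{\rm cs}(\Lambda)$ be the set of capacity tuples for which some $h\in\Lambda$

- agrees with the true entropies of the sources and auxiliary variables, and
- satisfies the linear encoding, decoding and capacity constraints.

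Then $\mathcal R_{\rm cs}\subseteq\mathcal R'_{\rm cs}(\Lambda)$. Taking $\Lambda=\Gamma$ gives the improved linear programming bound of [1].

### B. Semialgebraic Sets

**Definition 1 (Semialgebraic set).** A subset of a Euclidean space is *semialgebraic* if it is a finite Boolean combination of sets defined by polynomial inequalities with real coefficients. A function is semialgebraic if its graph is.

We use two standard facts [17].

- **(S1)** Sets and functions defined from semialgebraic sets by first-order formulas are semialgebraic. This covers projections, closures, dual cones and parametrized maxima.
- **(S2)** A semialgebraic function $f:(0,1)\to\mathbb R$ either vanishes near $0$ or satisfies $f(\delta)\sim c\,\delta^r$ as $\delta\to0$, with $c\ne0$ and $r$ rational.

Both facts also hold for globally subanalytic sets, a class that contains every compact subanalytic set [18].

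### C. The Ingleton Inequality and Common Information

Let $X,Y$ be correlated sources and let $A,B$ be auxiliary random variables. Define

$$G\triangleq I(X;Y)-I(X;Y|A)-I(X;Y|B)-I(A;B),\tag{1}$$

$$\Delta\triangleq I(A;X|Y)+I(A;Y|X)+I(B;X|Y)+I(B;Y|X).\tag{2}$$

The Ingleton inequality is $G\le0$. It holds for linearly correlated variables but not in general. The quantity $\Delta$ measures how far $A$ and $B$ are from being common information of $X$ and $Y$. In particular, it is small for the auxiliary variables proposed in [1], which are nearly functions of each source.

If $\Delta=0$ then $G\le0$. Dougherty, Freiling and Zeger [7] found a family of inequalities with exponentially growing coefficients that makes this implication quantitative. Its stability and that of related implications are studied in [10], [11].

Gómez, Mejía and Montoya [8] observed that this family would rule out a semialgebraic description if a corresponding conditional Ingleton inequality were *essentially conditional* in the sense of Kaced and Romashchenko [9]. We follow their strategy. What it requires is a family of examples with $G/\Delta$ unbounded. The problem is still listed as open in [12], where it is shown that Gaussian examples do not suffice.

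The undecidability theorems of [13], [14] concern an unbounded number of variables. They do not determine the shape of any single cone.

## III. Ingleton Violation by Almost Common Information

### Notations

For $\delta>0$ let

$$\phi(\delta)\triangleq\max\{G(h):h\in\overline{\Gamma_4^*},\ h(X,Y,A,B)\le1,\ \Delta(h)\le\delta\}.\tag{3}$$

The feasible set is compact and contains $0$, so $\phi(\delta)\ge0$.

We use two identities, both obtained by expanding into joint entropies. With $Z=(X,Y)$,

$$G=I(A;Z)+I(B;Z)-I(A;B)-I(X;Y)-\Delta,\tag{4}$$

$$G=H(X|Y)-H(X|A,B)-I(A;B|X)-I(A;X|Y)-I(B;X|Y).\tag{5}$$

### A. An Upper Bound

The next proposition is a variant of the exponential family in [7]. We include a direct proof.

**Proposition 1.** For all $X,Y,A,B$ and every integer $k\ge1$,

$$G\le(k-1)\Delta+2^{-k}H(X,Y).\tag{6}$$

*Proof.* Put $R=I(A;Z)+I(B;Z)-I(A;B)$. Adjoin variables $A_i,B_i$, $i=1,\dots,k$, such that $(A_i,Z)$ has the law of $(A,Z)$ and $(B_i,Z)$ has the law of $(B,Z)$. Choose them so that, given $Z$, these $2k$ variables and the pair $(A,B)$ are mutually independent. Let

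$$W_j=(A_1,B_1,\dots,A_j,B_j),\qquad f(j)=I(W_j;Z),\qquad f(0)=0.$$

Conditional mutual information is subadditive over variables that are independent given $Z$. Therefore

$$f(k)\le I(X;Y)+I(W_k;X|Y)+I(W_k;Y|X)\le I(X;Y)+k\Delta.\tag{7}$$

For $0\le j<k$, data processing gives

$$I(A;W_j)+I(B;W_j)-I(A;B)\le I(A,B;W_j)\le f(j).$$

Also,

$$I(A;Z)-I(A;W_j)=I(A_{j+1};Z|W_j)\le f(j+1)-f(j),$$

and the same bound holds for $B$. Adding the three inequalities gives $R\le2f(j+1)-f(j)$, that is,

$$R-f(j+1)\le\tfrac12\bigl(R-f(j)\bigr).$$

Hence $R\le f(k)+2^{-k}R$. Since $R\le I(A,B;Z)\le H(Z)$, the claim follows from (4) and (7). ∎

### B. Construction of Auxiliary Random Variables

To make $G/\Delta$ large, we let $Y$ differ from $X$ in one random bit. Each auxiliary variable reveals many bits of $X$, but never the flipped one. Together they reveal all the other bits. The difficulty is to arrange this so that neither variable says much about the flipped position, and the two variables are nearly independent given $X$.

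**Definition 2 (Erasure construction).** Let $\mathcal J$ be a set of $n$ positions and let $U,V$ be jointly distributed random variables. Attach a subset $S_u\subseteq\mathcal J$ to each value of $U$, and a subset $T_v\subseteq\mathcal J$ to each value of $V$. Put

$$J=S_U\cap T_V.$$

Let $X$ be uniform on $\{0,1\}^{\mathcal J}$ and independent of $(U,V)$. Let $Y$ be $X$ with the bits in $J$ flipped, and let

$$A=\bigl(U,(X_j)_{j\notin S_U}\bigr),\qquad B=\bigl(V,(X_j)_{j\notin T_V}\bigr).$$

**Proposition 2 (Property 1: Entropies).** In Definition 2,

$$H(X|Y)=H(J),\qquad H(X|A,B)=\mathbb E|J|,\qquad I(A;B|X)=I(A;B|Y)=I(U;V),$$

and $H(X,Y,A,B)=n+H(U,V)$. Moreover,

$$\Delta=2I(J;U)+2I(J;V),\tag{8}$$

$$G=H(J)-\mathbb E|J|-I(U;V)-I(J;U)-I(J;V).\tag{9}$$

*Proof.* Given $X$, the variables $Y,A,B$ are equivalent to $J,U,V$ respectively, and $(J,U,V)$ is independent of $X$. Hence

$$H(Y|X)=H(J),\qquad I(A;B|X)=I(U;V),$$

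$$I(A;Y|X)=I(J;U),\qquad I(B;Y|X)=I(J;V).$$

The same observation gives the total entropy.

The word $Y$ is also uniform and independent of $(U,V)$. Since $J\subseteq S_U$ and $J\subseteq T_V$, the variables $A$ and $B$ are unchanged if $Y$ replaces $X$ in their definitions. So the four equalities also hold with $X$ and $Y$ exchanged. This proves (8).

Finally, $(A,B)$ reveals $(U,V)$ and exactly those bits of $X$ outside $J$. Thus $H(X|A,B)=\mathbb E|J|$, and (9) follows from (5). ∎

We now need two nearly independent sets that meet in one point, where each set alone says little about that point. Tangent spheres in high dimension have this property. The idea is Behrend's [15], and it underlies the constructions of dense graphs made of induced matchings in [16], [19]. Such graphs have also been used in coded caching [20]. The new step here is their conversion into entropy functions through Definition 2.

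**Proposition 3 (Property 2: Tangent spheres).** For every integer $d\ge4$ there is an instance of Definition 2 with $n=2^{d^2}$ in which $J$ is a single point, uniform on $\mathcal J$, and

$$I(J;U)\le3d,\qquad I(J;V)\le4d,\qquad I(U;V)\le7d,\qquad H(U,V)=2d^2.$$

*Proof.* Let $q=2^d$ and $\mathcal J=\{0,\dots,q-1\}^d\subset\mathbb Z^d$. Let $M$ and $\alpha$ be independent and uniform on $\mathcal J$. With the Euclidean norm, define

$$\beta=M-\alpha,\qquad\rho=\|\alpha-\beta\|^2,\qquad U=(\alpha,\rho),\qquad V=(\beta,\rho),$$

$$S_U=\{j\in\mathcal J:\|j-2\alpha\|^2=\rho\},\qquad T_V=\{j\in\mathcal J:\|j-2\beta\|^2=\rho\}.$$

Since $M-2\alpha=\beta-\alpha$ and $M-2\beta=\alpha-\beta$, the point $M$ lies in both sets. For any $j$, the parallelogram law gives

$$\|j-2\alpha\|^2+\|j-2\beta\|^2=2\|j-M\|^2+2\rho.$$

So no other point lies in both sets, and $J=\{M\}$.

The integer $\rho$ lies in $[0,4dq^2)$. Hence

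$$H(\rho)\le2d+2+\log d\le3d.$$

The vector $\beta$ takes fewer than $(2q)^d$ values, so $H(\beta)\le d^2+d$. On the other hand $H(\beta|\alpha)=H(\beta|M)=d^2$. Therefore

$$I(M;\alpha)=0,\qquad I(M;\beta)\le d,\qquad I(\alpha;\beta)\le d.$$

Appending $\rho$ to one argument increases a mutual information by at most $3d$. This gives the three bounds. Finally, $H(U,V)=H(\alpha,\beta)=2d^2$. ∎

By Propositions 2 and 3, for every $d\ge4$ there are four random variables with

$$G\ge d^2-14d-1,\qquad\Delta\le14d,\qquad H(X,Y,A,B)\le2^{d^2+1}.\tag{10}$$

In particular, no constant $c$ makes $G\le c\Delta$ a valid information inequality.

### C. Rate of Growth

**Theorem 1.** For $0<\delta\le1/2$,

$$\frac{\delta}{14}\Bigl(\sqrt{\log(1/\delta)}-16\Bigr)\ \le\ \phi(\delta)\ \le\ \delta\bigl(\log(1/\delta)+1\bigr).\tag{11}$$

*Proof.* Write $L=\log(1/\delta)$. Inequality (6) is linear, so it holds on $\overline{\Gamma_4^*}$. Taking $k=\lceil L\rceil$ gives the upper bound.

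The lower bound is trivial if $\sqrt L\le16$. Otherwise let $d=\lfloor\sqrt L\rfloor$, and multiply the entropy function in (10) by $\delta/(14d)$. The result lies in the cone $\overline{\Gamma_4^*}$ and has $\Delta\le\delta$. Its total entropy is at most $1$, because $2^{d^2}\le1/\delta$. Its value of $G$ is at least

$$\frac{\delta\,(d-15)}{14}\ge\frac{\delta\,(\sqrt L-16)}{14}.\qquad∎$$

## IV. Looseness of Finite Descriptions

### A. Polynomial Inequalities

**Theorem 2 (No finite algebraic description).** The cone $\overline{\Gamma_N^*}$ is semialgebraic if and only if $N\le3$. For $N\ge4$ it is not even subanalytic.

*Proof.* For $N\le3$ the cone is polyhedral [4]. For $N>4$, setting the entropies of the last $N-4$ variables to zero gives a linear section that is a copy of $\overline{\Gamma_4^*}$. It therefore suffices to treat $N=4$.

Suppose that $\overline{\Gamma_4^*}$ is subanalytic, as every semialgebraic set is. Its part with total entropy at most $1$ is then compact and subanalytic. By (S1), (S2) and (3), $\phi$ either vanishes near $0$ or satisfies $\phi(\delta)\sim c\,\delta^r$ with $c>0$.

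The lower bound in (11) shows that $\phi(\delta)/\delta\to\infty$. This excludes the first case and forces $r<1$. The upper bound in (11) forces $r\ge1$. This is a contradiction. ∎

**Corollary 1.** Let $N\ge4$. The cone $\overline{\Gamma_N^*}$ is not the projection of the feasible set of any finite linear, semidefinite or polynomial program. The cone of valid linear information inequalities in $N$ variables is not semialgebraic.

*Proof.* Apply (S1), noting that a closed convex cone is the dual of its dual. ∎

### B. Bounded Alphabets

We next consider descriptions from the inside. Define

$$\Psi\triangleq\Delta+H(X|A,B)+I(A;B|X)+I(A;B|Y).\tag{12}$$

In the examples of Proposition 3, $H(X|Y)=d^2$ and $\Psi\le28d+1$. The following proposition shows that such behaviour requires large source alphabets, however large the alphabets of $A$ and $B$ may be.

**Proposition 4.** There is an absolute constant $c_0$ such that, whenever $X$ and $Y$ take values in $\mathcal X$ and $\mathcal Y$,

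$$H(X|Y)\le c_0\,|\mathcal X|\,|\mathcal Y|\,\Psi.\tag{13}$$

*Proof.* The inequality is homogeneous, so in this proof we measure information in nats. All implied constants are absolute.

Fix a pair $(x,y)$ of probability $\epsilon>0$. Let $p_x=\Pr(X=x)$, $p_y=\Pr(Y=y)$, $p_*=\min(p_x,p_y)$ and $L=\Psi/\epsilon$. This pair contributes $\epsilon\ln(p_y/\epsilon)$ to $H(X|Y)$. Call the pair *light* if $\epsilon\le p_y/2$.

Let $\pi,\pi_x,\pi_y$ be the laws of $(A,B)$ given $(X,Y)=(x,y)$, given $X=x$, and given $Y=y$. Let $\mu,\mu_x,\mu_y$ be the respective products of their marginals. Keeping single terms in the sums that define $\Psi$ gives

$$D(\mu\|\mu_x)+D(\mu\|\mu_y)\le L,\qquad D(\pi_x\|\mu_x)\le\frac{\Psi}{p_x},\qquad D(\pi_y\|\mu_y)\le\frac{\Psi}{p_y}.\tag{14}$$

*Step 1: light pairs have small probability.* The maximum a posteriori estimate of $X$ from $(A,B)$ errs with probability at most $H(X|A,B)\le\Psi$. Let $\mathcal D$ be the set of $(a,b)$ on which this estimate is $x$. Then

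$$\pi_x(\mathcal D^c)\le\Psi/p_x,\qquad\pi_y(\mathcal D)\le(\epsilon+\Psi)/p_y.$$

For any distributions $P,Q$ we have $\|\sqrt P-\sqrt Q\|_2^2\le D(P\|Q)$. So (14) and the triangle inequality give

$$\sqrt{\mu_x(\mathcal D^c)}\le2\sqrt{\Psi/p_x},\qquad\sqrt{\mu_y(\mathcal D)}\le\sqrt{\epsilon/p_y}+2\sqrt{\Psi/p_y}.$$

By Jensen's inequality and the first bound in (14), $\sum\sqrt{\mu_x\mu_y}\ge e^{-L/2}$. Applying the Cauchy–Schwarz inequality on $\mathcal D$ and on $\mathcal D^c$ yields

$$e^{-L/2}\le\sqrt{\epsilon/p_y}+4\sqrt{L\epsilon/p_*}.\tag{15}$$

For a light pair, the right side is at most $2^{-1/2}+4\sqrt L$. This forces $L\ge1/200$, that is, $\epsilon\le200\Psi$. Inequality (15) then also gives

$$\ln(p_*/\epsilon)\le L+2\ln(1+4\sqrt L)=O(L).\tag{16}$$

*Step 2: each light pair contributes $O(\Psi)$.* If $p_*=p_y$, this is (16). Suppose instead that $p_*=p_x$.

For $u>0$ we have $|\ln u|\le1+(u-1-\ln u)$, and the term in parentheses is nonnegative. Apply this with $u=\mu_y/\pi_y$. Since $\epsilon\pi\le p_y\pi_y$, we obtain

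$$\mathbb E_\pi\Bigl|\ln\frac{\mu_y}{\pi_y}\Bigr|\le1+\frac{p_y}{\epsilon}D(\pi_y\|\mu_y)\le1+L.$$

The same bound holds with $x$ in place of $y$. For every product law $\nu$ we have $D(\pi\|\nu)=D(\pi\|\mu)+D(\mu\|\nu)$. Hence

$$\begin{aligned}
D(\pi\|\pi_y)&\le D(\pi\|\mu_y)+1+L\\
&\le D(\pi\|\mu_x)+1+2L\\
&\le D(\pi\|\pi_x)+2+3L\\
&\le\ln(p_x/\epsilon)+2+3L=O(L).
\end{aligned}$$

By Bayes' rule,

$$\epsilon\ln\frac{p_y}{\epsilon}=\epsilon D(\pi\|\pi_y)+\epsilon\,\mathbb E_\pi\ln\frac1{\Pr(X=x\mid Y=y,A,B)}.$$

The first term is $O(\Psi)$. The second is one of the nonnegative terms that sum to $H(X|Y,A,B)\le\Psi$.

*Step 3: the remaining pairs.* For each $y$, at most one pair is not light. Its contribution is at most $p_y-\epsilon$. This is the total probability of the other pairs with the same $y$, all of which are light. By Step 1 it is at most $200|\mathcal X|\Psi$.

Summing over all pairs proves (13). ∎

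**Theorem 3 (No cardinality bound).** Let $\Gamma_{4,m}$ be the closed convex cone generated by the entropy functions of quadruples in which $X$ and $Y$ take at most $m$ values each, with $A$ and $B$ unrestricted. Then $\Gamma_{4,m}\ne\overline{\Gamma_4^*}$ for every $m$.

*Proof.* By Proposition 4, the linear inequality $H(X|Y)\le c_0m^2\Psi$ holds on $\Gamma_{4,m}$. The examples of Proposition 3 violate it once $d^2>c_0m^2(28d+1)$. ∎

Thus a four-variable information inequality cannot be certified by checking all distributions up to some fixed alphabet size. The effect already appears in blocks of the most familiar correlated source.

**Example 1 (Doubly symmetric binary source).** Let $X$ and $Y$ consist of $n$ independent pairs of uniform bits, each pair differing with probability $p$, where $p\to0$. For $n=1$, every choice of $A,B$ satisfies $H(X|Y)\le4c_0\Psi$.

Now let $d$ be the largest integer with $\theta\triangleq p\,2^{d^2}\le1/d$, and take $n=2^{d^2}$. Then $\log(1/\theta)=O(d)$. Let $J$ be the set of flipped positions. If $|J|=1$, draw $(U,V)$ from its conditional law given $J$ in Proposition 3. Otherwise put $U=V=J$ and $S_U=T_V=J$. The values of $U$ and $V$ record which case occurred.

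Let $J'=J$ if $|J|\ge2$, and $J'=\emptyset$ otherw. Each of $I(U;V)$, $I(J;U)$ and $I(J;V)$ is at most

$$H(\mathbf 1_{|J|=1})+7d\theta+H(J').$$

The first term is $O(\theta d)$. Each position lies in $J'$ with probability at most $p\theta$, so

$$H(J')=O\bigl(\theta^2\log(1/(p\theta))\bigr)=O(\theta d).$$

Also $\mathbb E|J|=\theta$ and $H(J)\ge\theta d^2$. Proposition 2 now gives

$$\frac{\Psi}{H(X|Y)}=O\Bigl(\frac1{\sqrt{\log(1/p)}}\Bigr),\qquad\frac{G}{H(X|Y)}\to1.$$

So an entropy inequality obeyed by all single-letter auxiliary variables of this source fails for block variables by an unbounded factor. (End of Example 1)

### C. Networks

We use the following case of the duality theorem of [3]. There is an acyclic network with independent messages, and there are linear maps $\lambda$ and $\omega$, such that for $h\in\Gamma_4$ the following are equivalent:

- $h\in\overline{\Gamma_4^*}$;
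- the message rates $\lambda(h)$ are achievable, with vanishing error probability, under link capacities $\omega(h)$.

**Corollary 2.** There is a network with independent uniform binary sources whose region $\mathcal R_{\rm cs}$ is not semialgebraic. For this network, $\mathcal R'_{\rm cs}(\Lambda)\ne\mathcal R_{\rm cs}$ for every finite choice of auxiliary random variables and every semialgebraic $\Lambda$.

*Proof.* Start from the network above, and consider $h\in\Gamma_4$ with all $\lambda_s=\lambda_s(h)\le1$. Replace message $s$ by a uniform binary source at a new node. Give this node unit-capacity links to the nodes where the message was available. Give it also a link of capacity $1-\lambda_s$ to a new relay, which has unit-capacity links to the sinks demanding $s$.

If the rates $\lambda(h)$ are achievable in the old network, then the new capacity tuple is achievable: send the remaining fraction of each source through its relay.

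Conversely, take codes of block length $n$ for the new network. Each relay receives a function of one source. Given the values of these functions, the sources are independent and uniform on the corresponding fibres. With probability tending to one, fibre $s$ has at least $2^{n(\lambda_s-o(1))}$ elements for every $s$. So some values give both large fibres and vanishing conditional error probability. Fixing these values yields codes of rates $\lambda(h)$ for the old network.

Hence $\{h\in\overline{\Gamma_4^*}:\lambda_s(h)\le1\text{ for all }s\}$ is the intersection of $\Gamma_4$ with an affine preimage of $\mathcal R_{\rm cs}$. This set generates the cone $\overline{\Gamma_4^*}$. By Theorem 2 and (S1), $\mathcal R_{\rm cs}$ is not semialgebraic. On the other hand, $\mathcal R'_{\rm cs}(\Lambda)$ is semialgebraic by (S1). ∎

## V. Relation to the Ruzsa–Szemerédi Problem

Theorem 1 places the exponent of the logarithm in $\phi(\delta)/\delta$ between $1/2$ and $1$. We have not determined it. The next proposition explains why lowering the upper exponent is likely to be difficult.

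Consider a bipartite graph with $n$ vertices on each side and $\eta n^2$ edges, whose edge set is a disjoint union of $n$ induced matchings. Ruzsa and Szemerédi [16] proved that $\eta\to0$ as $n\to\infty$. The best bound we know of, due to Fox [21], decays only exponentially in $\log^*n$.

**Proposition 5.** Suppose that $\phi(\delta)=O\bigl(\delta(\log(1/\delta))^{1-\gamma}\bigr)$ for some $0<\gamma<1$. Then every such graph has $\eta\le2^{-\Omega((\log n)^\gamma)}$.

*Proof.* Let $t=\max\{1,\log(1/\eta)\}$. We may assume $t\le\log n$.

In Definition 2, let $\mathcal J$ be the set of matchings and let $(U,V)$ be a uniformly random edge. Let $S_u$ and $T_v$ be the sets of matchings that meet $u$ and $v$. Because the matchings are induced, $J$ consists of the single matching that contains the edge.

Any two of $U,V,J$ determine the edge, which has entropy at least $2\log n-t$. Each of the three has entropy at most $\log n$. So their pairwise mutual informations are at most $t$, and $H(J)\ge\log n-t$.

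Proposition 2 gives $G\ge\log n-4t-1$, $\Delta\le4t$, and total entropy at most $3n$. Therefore

$$\log n-4t-1\le3n\,\phi\Bigl(\frac{4t}{3n}\Bigr)=O\bigl(t(\log n)^{1-\gamma}\bigr).$$

It follows that $t=\Omega((\log n)^\gamma)$. ∎

## VI. Conclusion

Two correlated sources and two auxiliary random variables already have an entropy region that no finite system of polynomial inequalities describes and no bounded alphabet generates. For every $m$ and every semialgebraic $\Lambda\supseteq\overline{\Gamma_4^*}$,

$$\Gamma_{4,m}\subsetneq\overline{\Gamma_4^*}\subsetneq\Lambda.$$

Four is the smallest number of variables for which this happens. Consequently, no finite addition of auxiliary variables and linear or polynomial constraints makes the geometric outer bounds exact for all networks. It remains open to find the true order of $\phi$, and to decide whether $\overline{\Gamma_4^*}$ can be approximated algorithmically to any given accuracy.
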